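\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Inverse scattering for Gowdy spacetimes on the three-torus, and the
connection formula between the big bang and the infinite future}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a closed formula for the Kasner exponents at the big bang of a vacuum
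$T^3$ Gowdy spacetime in terms of its gravitational radiation at infinitely late
times. It holds at every point of the singularity, without polarization or
smallness assumptions, and gives the asymptotic velocity $v$ through $\cos\pi v$.
Its ingredients are a nonlinear Abel transform and a matrix of Gamma functions.
We further construct a complete set of monodromy data for spatially periodic
solutions with non-resonant Noether charge, and recover the solution from them by
a Riemann--Hilbert problem. Evaluating these data at both ends of time, we solve
the full connection problem for non-resonant low-velocity solutions.
\end{abstract}

\section{Introduction}

Gowdy spacetimes \cite{Gowdy,Moncrief} on the three-torus are inhomogeneous vacuum
cosmologies that start at a big bang and expand forever. They are among the few
such models whose two ends are understood for large data. At the singularity each
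spatial point has its own Kasner exponents \cite{KR,Rendall,R06}, a fact that
underlies Ringstr\"om's proof of strong cosmic censorship in this class
\cite{R09}. In the future the geometry consists of decaying waves on a slowly
moving background \cite{Berger,R04}. The \emph{connection problem} asks how the two
regimes are related. For polarized waves the equation is linear, and the answer
follows from Bessel asymptotics (see \cite{Jurke,R05} for the expanding direction).
For general waves of two polarizations we know of no earlier formula.

The equations have a Lax pair \cite{BZ,Maison}, and Riemann--Hilbert methods
\cite{HE} have been applied to cylindrical waves \cite{KS} and to colliding plane
waves \cite{AG,LM}. Periodic boundary conditions are harder, because the Lax pair
depends explicitly on the space variable: the trace of its holonomy around the
circle is not conserved. Integrals of motion in the periodic setting were studied
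in \cite{MS}. Torre \cite{Torre} described all observables of the polarized model,
and Niedermaier and Sedighi Jafari \cite{NS} recently constructed Dirac observables
of Gowdy cosmologies that stay regular at the big bang.

In this paper we turn the holonomy around the circle into a difference equation in
the spectral parameter. This gives conserved quantities that we prove to be
complete, and that we compute at $t=0$ and at $t=\infty$. Equating the two values,
as one does for Painlev\'e equations \cite{IN}, gives the connection formula.

\subsection*{Overview of the results}

The metric is
\[
t^{-1/2}e^{\Lambda/2}(-dt^2+d\theta^2)+t\left[e^P(dx+Q\,dy)^2+e^{-P}dy^2\right],
\]
where $P,Q,\Lambda$ are smooth functions of $t>0$ and
$\theta\in\mathbb R/2\pi\mathbb Z$. The vacuum equations give $\Lambda$ by
quadrature, once $P,Q$ satisfy
\begin{equation}\label{gowdy}
\begin{gathered}
P_{tt}+\tfrac1tP_t-P_{\theta\theta}=e^{2P}(Q_t^2-Q_\theta^2),\\
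Q_{tt}+\tfrac1tQ_t-Q_{\theta\theta}=-2(P_tQ_t-P_\theta Q_\theta).
\end{gathered}
\end{equation}
By a \emph{solution} we mean any smooth periodic solution of \eqref{gowdy}. The
integral constraint that makes $\Lambda$ periodic will not be needed.

Let $G=SL(2,\mathbb R)$ and $K=SO(2)$, and let $\fk$, $\fp$ be the real
antisymmetric and symmetric traceless matrices. We denote the Pauli matrices by
$\sigma_i$. A solution is a map $u=gK$ to the hyperbolic plane $G/K$, with
\begin{equation}\label{iwasawa}
g=n(Q)e^{P\sigma_3/2},\qquad n(Q)=\begin{pmatrix}1&0\\Q&1\end{pmatrix}.
\end{equation}
For this or any other periodic lift $g$ of $u$, called a \emph{frame}, we write
$g^{-1}dg=A+B$ with $A\in\fk$, $B\in\fp$, and we set $J=gBg^{-1}$. The mean over a
period is $\av{\cdot}$. The Noether charge
\[
\Theta=\av{tJ_t},\qquad \nu^2:=2\tr\Theta^2,
\]
is conserved and has eigenvalues $\pm\nu/2$. We call $\Theta$, and the solution,
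\emph{non-resonant} if $\nu\notin\mathbb Z\setminus\{0\}$.

At the singularity, the asymptotic velocity
$v(\theta)=\lim_{t\to0}|tP_t(t,\theta)|$ exists at every point \cite{R06}. The
Kasner exponents at $\theta$ are $(v^2-1,\,2-2v,\,2+2v)/(v^2+3)$.

To describe the future, let $\partial^{-1}c$ be the mean-zero primitive of
$c-\av c$, and put
\[
s[c]:=\tfrac14\av{[\partial^{-1}c,c]}.
\]
Proposition \ref{prop:rad} attaches to each solution its \emph{radiation data}.
These are two continuous periodic mean-zero profiles $a_\pm$ with values in $\fp$,
and a drift $\mu\in\fp$, defined up to a common rotation by $K$. With
\[
s_\pm:=\pm s[a_\pm]\in\fk,\qquad \Theta_\infty:=\mu+s_++s_-,
\]
they describe the solution as $u=\gamma(t)e^{X}K$, where
$t\gamma^{-1}\dot\gamma\to\Theta_\infty$ and
\[
X=\frac1{2\sqrt t}\sum_\pm\pm\Ad\big((2t)^{-s_\pm}\big)\,
\partial^{-1}a_\pm(\theta\pm t)+O(t^{-1}).
\]
One has $\nu^2=2\tr\Theta_\infty^2$.

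Our formulas have two ingredients. The first is the \emph{nonlinear Abel transform}
of a periodic mean-zero matrix function $c$ with $s[c]\in\fk$:
\begin{equation}\label{abel}
\mathcal L[c]:=\lim_{R\to\infty}f(R)\,R^{-s[c]},\qquad
f'(x)=f(x)\frac{c(x)}{\sqrt{2x}},\qquad f(0)=1.
\end{equation}
For real $w$ we set
\begin{equation}\label{Ls}
L^{in}_\pm(w):=\mathcal L[\mp i\,a_\pm(w\pm\cdot)]\in SU(2),\qquad
L^{out}_\pm(w):=\mathcal L[-a_\pm(w\mp\cdot)]\in G.
\end{equation}
The second consists of three constant matrices, in which the Gamma functions are
evaluated on the commuting matrices $s_\pm$:
\begin{equation}\label{Phi}
\begin{split}
\Phi:={}&\frac{\Gamma(\frac12-2s_+)\,\Gamma(\frac12+2s_-)}
{\Gamma(\frac{1+\nu}2-s_++s_-)\,\Gamma(\frac{1-\nu}2-s_++s_-)}\\
&-i\,\frac{\Gamma(\frac12-2s_+)\,\Gamma(\frac12-2s_-)}
{\Gamma(1+\frac\nu2-s_+-s_-)\,\Gamma(1-\frac\nu2-s_+-s_-)}\,\mu ,
\end{split}
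\end{equation}
\begin{equation}\label{Phipm}
\Phi_\pm^{-1}:=\sum_{\varepsilon=\pm1}
\frac{\Gamma(\frac12-2s_\pm)\,\Gamma(1-\varepsilon\nu)}
{\Gamma(1-\frac{\varepsilon\nu}2-s_+-s_-)\,
\Gamma(\frac{1-\varepsilon\nu}2-s_\pm+s_\mp)}
\left(\frac12+\frac{\varepsilon\Theta_\infty}{\nu}\right).
\end{equation}
Formula \eqref{Phipm} is used only in the non-resonant case, and is read as a limit
when $\nu=0$.

\begin{theorem}\label{thm:kasner}
For every solution of \eqref{gowdy} and every point $w$ of the circle,
\begin{equation}\label{main}
\cos\pi v(w)=\tfrac12\tr\big(U_\infty U_\infty^{T}\big),\qquad
U_\infty(w):=L_+^{in}(w)\,\Phi\,L_-^{in}(w)^{-1}.
\end{equation}
\end{theorem}

This determines $v$ up to $v\mapsto 2k\pm v$, $k\in\mathbb Z$. For an open and dense
set of solutions one has $0<v<1$ outside finitely many points \cite{R09}, and there
\eqref{main} gives the Kasner exponents themselves.

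The velocity is one of four free functions at the singularity. A solution has
\emph{low velocity} if
\begin{equation}\label{low}
P=-v\log t+\phi+R_1,\qquad Q=q+t^{2v}(\psi+R_2),\qquad 0<v<1,
\end{equation}
where $v,\phi,q,\psi$ are smooth periodic functions of $\theta$, and $R_i$,
$t\partial_tR_i$, $\partial_\theta R_i$ are uniformly $O(t^\delta)$ for some
$\delta>0$. These are the solutions built from data on the singularity in
\cite{KR,Rendall}. We collect the four functions into
\[
V=-\frac v2\sigma_3,\qquad
g_0=n(q)\begin{pmatrix}1&\psi e^{2\phi}\\0&1\end{pmatrix}e^{\phi\sigma_3/2},
\qquad \cJ=g_0Vg_0^{-1}.
\]
Then $\av\cJ=\Theta$. Let $\chi^0_\pm(\theta;w)$ be the solutions of
\begin{equation}\label{chi0}
\partial_\theta\chi^0=\chi^0\,\frac{\cJ(\theta)}{w-\theta}
\end{equation}
on $\pm(w-\theta)>0$ that behave as $|w-\theta|^{-\Theta}$ at infinity, in the sense
of Section \ref{sec:jost}. Define
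\begin{equation}\label{H}
H_\pm(w):=\lim_{d\to0^+}\chi^0_\pm(w\mp d;w)\,g_0(w)\,(2d)^{V(w)}.
\end{equation}

\begin{theorem}\label{thm:full}
Let $u$ be a non-resonant low-velocity solution. There are $N\in G$ and, for each
real $w$, rotations $k_\pm(w)\in K$ such that
\begin{equation}\label{full}
\av\cJ=N\Theta_\infty N^{-1},\qquad
H_\pm=N\,\Phi_\pm\,(L^{out}_\pm)^{-1}k_\pm,\qquad
e^{-i\pi V}=k_+^{-1}U_\infty k_- .
\end{equation}
Conversely, if \eqref{full} holds between the singularity data of $u$ and the
radiation data of a solution $u'$, then $u'=N'u$ for a constant $N'\in G$.
\end{theorem}

A constant element of $G$ acts on the metric by a linear change of $x,y$, and the
radiation data do not see it. So \eqref{full} is the complete relation between the
two ends. The converse rests on the following inverse scattering theorem, which
makes no assumption at the singularity.

\begin{theorem}\label{thm:rh}
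A non-resonant solution is determined by $\Theta$ and its monodromy data
(Definition \ref{def:mon}). Its value at $(t,\theta)$ is recovered from the
Riemann--Hilbert problem of Definition \ref{def:rh}, whose solution is unique up to
a constant right factor in $K$.
\end{theorem}

\subsection*{Outline of the paper}

Section \ref{sec:toy} illustrates the argument in the linear case. In Section
\ref{sec:mon} we construct the monodromy data and prove Theorem \ref{thm:rh}. We
compute them at $t=\infty$ in Section \ref{sec:future}, and at $t=0$ in Section
\ref{sec:bang}, where Theorems \ref{thm:kasner} and \ref{thm:full} are proved. We
use two results of Ringstr\"om, stated in \eqref{decay} and \eqref{avel}.

\section{Polarized waves: a toy model}\label{sec:toy}

Write $\partial_\pm=\partial_t\pm\partial_\theta$. If $Q=0$, the integral
\[
I(w)=\int_{w-t}^{w+t}
\frac{tP_t+(w-\theta)P_\theta}{\sqrt{t^2-(w-\theta)^2}}\,d\theta
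\]
does not depend on $t$. It runs across the future light cone of the point $w$ of the
singularity, lifted to the universal cover. Letting $t\to0$ gives
$I=\pi\lim tP_t(t,w)$. At late times
$\partial_\pm P\approx t^{-1/2}f_\pm(\theta\pm t)+\alpha/t$ \cite{Jurke}. The waves
then contribute only near the two edges of the cone, and the zero mode only in its
bulk. Hence
\[
\pi\lim_{t\to0}tP_t(t,w)=\int_0^\infty\frac{f_+(w+x)}{\sqrt{2x}}\,dx+\pi\alpha
+\int_0^\infty\frac{f_-(w-x)}{\sqrt{2x}}\,dx .
\]
For example, the Bessel mode $P=Y_0(t)\cos\theta$ has $\alpha=0$ and
$f_\pm(x)=\sqrt{2/\pi}\cos(x\mp\pi/4)$, and both sides equal $2\cos w$.

The three terms become the three factors of $U_\infty$. The new effect of the
nonlinearity is that the waves also act in the bulk, through $s_\pm$.

\section{Monodromy data of periodic solutions}\label{sec:mon}

\subsection{The linear system and the shift by a period}\label{sec:jost}

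Put $A_\pm=A_t\pm A_\theta$, $B_\pm=B_t\pm B_\theta$ and
$D_\pm=\partial_\pm+\ad A_\pm$. Equations \eqref{gowdy} and the Maurer--Cartan
equation read
\begin{equation}\label{first}
D_+B_-=D_-B_+=-\frac{B_++B_-}{2t},\qquad
\partial_+A_--\partial_-A_+=-[B_+,B_-].
\end{equation}
They imply $\partial_t(tJ_t)=\partial_\theta(tJ_\theta)$, so $\Theta$ is conserved.
We use the Lax pair of \cite{BZ,Maison} in the form
\begin{equation}\label{lax}
\partial_\pm\Psi=\Psi\,(A_\pm+\lambda^{\pm1}B_\pm),\qquad
\lambda=\sqrt{\frac{w-\theta+t}{w-\theta-t}} .
\end{equation}
Here $\theta\in\mathbb R$, and $\lambda$ is holomorphic in $w$ outside
$[\theta-t,\theta+t]$ with $\lambda(\infty)=1$. On that segment we take the limit
from above, so that $\lambda=-i|\lambda|$. The system is compatible by \eqref{first}
and the identities
$\partial_\mp\lambda^{\pm1}=(\lambda^{\pm1}-\lambda^{\mp1})/2t$. Its
$\theta$-component is
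\[
\cA=A_\theta+\tfrac12(\lambda B_+-\lambda^{-1}B_-).
\]
Equivalently, $\chi=\Psi g^{-1}$ satisfies
\begin{equation}\label{chi}
\chi^{-1}\partial_\theta\chi=\frac{\lambda-\lambda^{-1}}2J_t
+\Big(\frac{\lambda+\lambda^{-1}}2-1\Big)J_\theta .
\end{equation}

The \emph{transport} from a point $p$ to a point $p'$ is $\Psi(p)^{-1}\Psi(p')$. It
is holomorphic near $w=\infty$, with value $g(p)^{-1}g(p')$. At fixed $t$, the maps
$w\mapsto\lambda^{\pm1}$ are continuous from $\{\operatorname{Im}w\ge0\}$ to
$L^1_{loc}(d\theta)$. So transports along $t=\mathrm{const}$ are continuous up to
real $w$, even across the edges $\theta=w\mp t$ of the cone.

The system is invariant under $(\theta,w)\mapsto(\theta+2\pi,w+2\pi)$, and we look
for solutions with the same invariance. If $T(w)$ is the transport from
$(t,\theta-2\pi)$ to $(t,\theta)$, invariance means
\begin{equation}\label{shift}
\Psi(t,\theta;w)=\Psi(t,\theta;w+2\pi)\,T(w),\qquad
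T(w)=1+\frac{2\pi\,g^{-1}\Theta g}{w}+O(w^{-2}),
\end{equation}
where the expansion follows from \eqref{chi}. Such difference equations go back to
Birkhoff \cite{Birkhoff}, and their limit of small step was studied in
\cite{Krichever,Roques}. We prove the version that we need.

\begin{lemma}\label{lem:diff}
Let $W(z)=\Theta/z+O(z^{-2})$ be bounded and holomorphic for $|z|>r_0$, with
$\Theta$ traceless and non-resonant, and let $0\le h\le2\pi$. Consider
\[
Y(z)=Y(z+h)\,(1+hW(z)),
\]
read as $Y'+YW=0$ if $h=0$. For large $r$ there is a holomorphic solution on
$\{\operatorname{Re}z\ge0,\ |z|\ge r\}$ with an asymptotic expansion
$z^\Theta Y\sim1+\sum_{k\ge1}F_kz^{-k}$. It is the only solution with an expansion
of this form as $z\to+\infty$. The radius $r$ can be chosen locally uniformly in
$(h,W)$, and $Y(z)$ is continuous in $(h,W)$, for the supremum norm on $W$.
\end{lemma}

\begin{proof}
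Let $F=1+\sum_{k=1}^nF_kz^{-k}$. The expression
\[
h^{-1}\big[(1+h/z)^{-\Theta}F(z+h)(1+hW(z))-F(z)\big]
\]
is holomorphic in $(h,1/z)$, also at $h=0$, and is $O(z^{-2})$. Its coefficient of
$z^{-k-1}$ is $-(k+\ad\Theta)F_k$ plus a polynomial in $h$, $F_1,\dots,F_{k-1}$ and
the Taylor coefficients of $W$. By non-resonance, exactly one choice of the $F_k$
makes it $O(z^{-n-2})$.

Fix $m$ with $\|z^\Theta\|\|z^{-\Theta}\|=O(|z|^m)$, take $n>2m$, and put
$Y_n=z^{-\Theta}F$. Then
\[
Y_n(z+h)(1+hW(z))=(1+hE(z))\,Y_n(z),\qquad E=O(|z|^{m-n-2}).
\]
Since $|z+kh|\ge(|z|+kh)/\sqrt2$, the product
\[
\Pi(z)=\cdots(1+hE(z+2h))(1+hE(z+h))(1+hE(z))
\]
converges and is $1+O(|z|^{m-n-1})$. Thus $Y=\Pi Y_n$ is a solution, and
$z^\Theta Y=F+O(|z|^{2m-n-1})$. All bounds are locally uniform in $(h,W)$. As
$h\to0$, the product $\Pi$ tends to the product integral of $E$, which gives the
solution for $h=0$. This proves continuity.

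Any solution with an expansion of the stated form has the coefficients $F_k$ found
above. Its product with $Y^{-1}$ on the right is $h$-periodic (constant if $h=0$)
and tends to $1$, so it equals $1$. The same argument shows that $Y$ does not depend
on $n$, so $Y$ has the full expansion.
\end{proof}

Let $u$ be non-resonant. Apply the lemma to \eqref{shift} at $(t,\theta)=(1,0)$, and
transport $gY$ to all other points. Extend the result to $\operatorname{Im}w\ge0$ by
the invariance under the shift. We obtain an invariant solution $\Psi_+$ of
\eqref{lax}, holomorphic for $\operatorname{Im}w>0$ and continuous up to real $w$.
At every $(t,\theta)$ it satisfies
\[
w^{\Theta}\,\Psi_+\sim g+\sum_{k\ge1}c_kw^{-k},\qquad
w\to\infty,\quad\operatorname{Re}w\ge0 .
\]
By uniqueness, the lemma applied at any other point, with $z=w-\theta$, gives the
same $\Psi_+$. Uniqueness also shows that $\Psi_+$ is real for $w\ge\theta+t$. Its
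determinant is periodic in $w$ and tends to $1$, so it equals $1$.

The reflection $(\theta,w)\mapsto(-\theta,-w)$ gives a second solution $\Psi_-$. It
satisfies $(-w)^\Theta\Psi_-\to g$ in $\operatorname{Re}w\le0$, and it is real for
$w\le\theta-t$. The solutions $\chi^0_\pm$ of \eqref{chi0} are defined in the same
way, with $g$ replaced by $1$.

\begin{definition}\label{def:mon}
For real $w$, let $g_\pm(t,w)=\Psi_\pm(t,w\mp t;w)\in G$, and let $U(t,w)$ be the
transport from $(t,w-t)$ to $(t,w+t)$. The \emph{monodromy data} are the triples
$(g_+,U,g_-)$, $w\in\mathbb R$, taken modulo
\begin{equation}\label{equiv}
(g_+,U,g_-)\sim(g_+k_+,\;k_+^{-1}Uk_-,\;g_-k_-),\qquad k_\pm\in K .
\end{equation}
\end{definition}

Inside the cone $\cA\in\fk+i\fp=\mathfrak{su}(2)$, so $U\in SU(2)$. A change of frame
acts by \eqref{equiv}. The isometry $u\mapsto Nu$ sends $(\Theta,g_\pm,U)$ to
$(N\Theta N^{-1},Ng_\pm,U)$.

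\begin{proposition}\label{prop:cons}
The monodromy data do not depend on $t$. The double coset $KUK$ is independent of $t$
for resonant solutions as well.
\end{proposition}

\begin{proof}
The lines $\theta\pm t=w+\epsilon$ have direction $\partial_\mp$. Along them the
coefficient in \eqref{lax} is $A_\mp+\lambda^{\mp1}B_\mp$, and
$\lambda^{\mp1}=O(|\epsilon|^{1/2})$. As $\epsilon\to0$ from either side, the
transport from time $t_1$ to time $t_2$ therefore tends to the transport
$k_\pm\in K$ of $A$ along the edge. Approaching the edges from outside gives
$g_\pm(t_2)=g_\pm(t_1)k_\pm$. Approaching them from inside, and using flatness in the
open cone, gives $U(t_2)=k_+^{-1}U(t_1)k_-$.
\end{proof}

\subsection{The Riemann--Hilbert problem: proof of Theorem \ref{thm:rh}}

The periodic functions $S=g_+Ug_-^{-1}$ and $M=g_+g_+^T$ depend only on the monodromy
data. They are periodic counterparts of the transition and monodromy matrices of
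cylindrical waves \cite{KS}.

\begin{definition}\label{def:rh}
Given $(t,\theta)$, the Riemann--Hilbert problem is to find
$SL(2,\mathbb C)$-valued functions $\Psi_\pm(w)$, holomorphic in the upper half-plane
and continuous on its closure, such that:
\begin{enumerate}
\item $\Psi_+=S\Psi_-$ on $\mathbb R$, and $\Psi_+\Psi_+^*=M$ on
$[\theta-t,\theta+t]$;
\item $\Psi_+$ is real on $[\theta+t,\infty)$, and $\Psi_-$ is real on
$(-\infty,\theta-t]$;
\item $(\pm w)^\Theta\Psi_\pm$ is bounded as $w\to\infty$ with
$\pm\operatorname{Re}w\ge0$.
\end{enumerate}
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:rh}]
The functions $\Psi_\pm(t,\theta;\cdot)$ of Section \ref{sec:jost} solve the problem.
The only point left to check is $\Psi_+\Psi_+^*=M$, and it holds because inside the
cone $\Psi_+$ is $g_+$ times a unitary matrix.

Let $\widetilde\Psi_\pm$ be another solution. The functions
$\Psi_+^{-1}\widetilde\Psi_+$ and $\Psi_-^{-1}\widetilde\Psi_-$ agree on $\mathbb R$,
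so they are one function $R(w)$. By condition 3 and the unit determinants, $R$ is
bounded. It is real on $\mathbb R$ outside the segment $[\theta-t,\theta+t]$, and
unitary on the segment.

By Schwarz reflection, $R$ is holomorphic on the Riemann sphere minus the segment,
with unitary boundary values on both sides. The maximum principle gives $\|R\|\le1$.
Since $\det R=1$, the matrix $R$ is unitary everywhere, hence constant. It is real,
so $R\in K$. Therefore
\[
u(t,\theta)=\lim_{w\to+\infty}w^\Theta\,\widetilde\Psi_+(w)\,K. \qedhere
\]
\end{proof}

\section{The expanding direction}\label{sec:future}

\subsection{Radiation data}

Ringstr\"om proved \cite[Proposition 1 of the arXiv version]{R04} that every solution
satisfies
\begin{equation}\label{decay}
\sup_\theta\big(|P_t|+|P_\theta|+e^P|Q_t|+e^P|Q_\theta|\big)=O(t^{-1/2}),
\qquad t\to\infty .
\end{equation}
In the frame \eqref{iwasawa} we have
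\begin{equation}\label{AB}
B=\tfrac12(dP\,\sigma_3+e^PdQ\,\sigma_1),\qquad A=-\tfrac i2e^PdQ\,\sigma_2 .
\end{equation}
So \eqref{decay} says that $B=O(t^{-1/2})$, in any frame. We need the following
refinement as an input. All estimates are uniform in $\theta$.

\begin{proposition}\label{prop:rad}
For every solution there are data $(a_+,a_-,\mu)$, a frame $g=\gamma(t)e^{X}$ with
$X\in\fp$, and mean-zero functions $\sa_\pm(t,\cdot)$ such that, up to
$O(t^{-1/2})$,
\[
\gamma^{-1}\Theta\gamma=\Theta_\infty,\qquad
t\gamma^{-1}\dot\gamma=\Theta_\infty,\qquad
\sa_\pm(t,\theta)=\Ad\big((2t)^{-s_\pm}\big)a_\pm(\theta\pm t).
\]
With $\sfb_\pm=\partial^{-1}\sa_\pm$ one has, up to $O(t^{-3/2})$,
\begin{equation}\label{fields}
X=\frac{\sfb_+-\sfb_-}{2\sqrt t},\qquad
B_\pm=\frac{\sa_\pm}{\sqrt t}+\frac\mu t,\qquad
A_\theta=-\frac{[\sfb_+-\sfb_-,\sa_+-\sa_-]}{8t}.
\end{equation}
\end{proposition}

\begin{proof}
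\emph{The centre of the loop.} The loop $u(t,\cdot)$ has a unique Riemannian centre of
mass, which is smooth in $t$. Lift it to $g_c(t)\in G$ with
$\eta=g_c^{-1}\dot g_c\in\fp$. We first use the frame $g=g_ce^X$, for which
$\av X=0$ and
\[
B=\cosh(\ad X)\,\eta\,dt+\frac{\sinh\ad X}{\ad X}\,dX,\qquad
A=-\sinh(\ad X)\,\eta\,dt-\frac{\cosh\ad X-1}{\ad X}\,dX .
\]
By \eqref{decay} the loop has diameter $O(t^{-1/2})$, so $X=O(t^{-1/2})$. Since
$\av{X_t}=0$, the formula for $B$ gives $dX,\eta=O(t^{-1/2})$ and
$\eta=\av{B_t}+O(t^{-3/2})$.

Split $g_c^{-1}\Theta g_c=m(t)+\kappa(t)$, where
\[
m=t\av{\cosh(\ad X)B_t}\in\fp,\qquad \kappa=t\av{\sinh(\ad X)B_t}\in\fk .
\]
Then $\kappa$ is bounded, and so is $m$, because $\tr m^2+\tr\kappa^2=\tr\Theta^2$.
Conservation of $\Theta$ gives $\dot m=[\kappa,\eta]$. Consequently, up to
$O(t^{-3/2})$,
\begin{equation}\label{rough}
\eta=\frac mt,\qquad \dot m=\frac{[\kappa,m]}t,\qquad
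B_\pm=\partial_\pm X+\frac mt,\qquad A_\pm=-\tfrac12[X,\partial_\pm X].
\end{equation}

\emph{The profiles.} Define
\[
r_\pm=\sqrt t\,B_\pm+\frac{X}{2\sqrt t}-\frac m{\sqrt t}
=\partial_\pm(\sqrt t\,X)+O(t^{-1}).
\]
These functions are bounded, $\av{r_\pm}=O(t^{-1})$, and
$\sqrt tX=\frac12\partial^{-1}(r_+-r_-)+O(t^{-1})$. Equations \eqref{first} and
\eqref{rough} give $\partial_\mp r_\pm=-[A_\mp,r_\pm]+O(t^{-3/2})$. In terms of
$\alpha_\pm(t,x)=r_\pm(t,x\mp t)$ and $\beta_\pm=\partial^{-1}\alpha_\pm$, this is
\begin{equation}\label{profile}
\begin{gathered}
\partial_t\alpha_\pm=t^{-1}[\omega_\pm,\alpha_\pm]+O(t^{-3/2}),\\
\omega_\pm=\pm\tfrac14\big[\beta_\pm(t,x)-\beta_\mp(t,x\mp2t),\;
\partial_x\beta_\mp(t,x\mp2t)\big]\in\fk .
\end{gathered}
\end{equation}

The mean of $\omega_\pm$ over the shift $2t$ is $s_\mp(t)$, where
$s_\pm(t):=\pm s[\alpha_\pm(t,\cdot)]$. Since $\partial_t\alpha_\pm=O(t^{-1})$, an
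integration by parts in the shift gives
\[
\int_{t_1}^{t_2}\big(\omega_\pm-s_\mp(t)\big)\frac{dt}t=O(t_1^{-1}),
\]
uniformly in $x$ and $t_2>t_1$. The group $K$ is abelian and acts isometrically. So
\eqref{profile} shows that $\Ad\big(\exp(-\int_1^ts_\mp(\tau)\,d\tau/\tau)\big)\alpha_\pm$
converges uniformly, at the rate $t^{-1/2}$.

The functional $s[\cdot]$ is invariant under rotations that do not depend on $x$.
Hence $s_\pm(t)$ converges at the same rate to a limit $s_\pm$. It follows that
\[
\alpha_\pm=\Ad\big((2t)^{s_\mp}\big)a_\pm+O(t^{-1/2}),
\]
where $a_\pm$ are continuous, have mean zero, and satisfy $s_\pm=\pm s[a_\pm]$.

\emph{The drift.} Up to $O(t^{-1/2})$,
\[
\kappa=\tfrac14\av{[\partial^{-1}(r_+-r_-),\,r_++r_-]}=s_++s_- ,
\]
because the mixed terms give the mean of
$\partial_\theta[\partial^{-1}r_+,\partial^{-1}r_-]$. By \eqref{rough},
$m=\Ad((2t)^{s_++s_-})\mu+O(t^{-1/2})$ for some $\mu\in\fp$.

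Finally, multiply the frame on the right by $(2t)^{s_++s_-}$, so that
$\gamma=g_c(2t)^{s_++s_-}$. This conjugates $X$, $B$ and $A_\theta$ by
$(2t)^{-s_+-s_-}$. Taking for $\sa_\pm$ the same conjugate of $r_\pm-\av{r_\pm}$
gives all the claims.
\end{proof}

\subsection{The hypergeometric model}

Put $\zeta=(\theta-w+t)/2t$. The edges of the cone are $\zeta=0$ and $\zeta=1$, and
$\lambda^2=(\zeta-1)/\zeta$. We will see that away from the edges \eqref{lax}
averages to
\begin{equation}\label{model}
\frac{dy}{d\zeta}=y\,\cM,\qquad
\cM=-\frac{s_+}\zeta-\frac{s_-}{\zeta-1}+(\lambda-\lambda^{-1})\mu .
\end{equation}
At infinity, $\cM=-\Theta_\infty/\zeta+O(\zeta^{-2})$.

\begin{lemma}\label{lem:hyp}
Fundamental solutions of \eqref{model} and their inverses are bounded on bounded
subsets of $\mathbb R\setminus\{0,1\}$. The solution on $(0,1)$ with
$y\,\zeta^{s_+}\to1$ at $0$ satisfies $y\,(1-\zeta)^{s_-}\to\Phi$ at $1$.

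In the non-resonant case, let $y_+$ on $\zeta<0$ and $y_-$ on $\zeta>1$ be the
solutions for which $|\zeta|^{\Theta_\infty}y_\pm$ is a power series in $1/\zeta$
with constant term $1$. Then $y_+|\zeta|^{s_+}\to\Phi_+$ at $0$, and
$y_-(\zeta-1)^{s_-}\to\Phi_-$ at $1$.
\end{lemma}

\begin{proof}
Choose a unitary basis in which $s_\pm=\frac i2j_\pm\sigma_3$ and
$\mu=\frac12\left(\begin{smallmatrix}0&p\\\bar p&0\end{smallmatrix}\right)$. Then
$\nu^2=|p|^2-j^2$, where $j=j_++j_-$. Write
$y=f\,|\zeta|^{-s_+}|1-\zeta|^{-s_-}$. Each row $(f_1,f_2)$ of $f$ satisfies
\[
f_1'=\tfrac12\bar p\,(\lambda-\lambda^{-1})\,e(\zeta)f_2,\qquad
f_2'=\tfrac12p\,(\lambda-\lambda^{-1})\,e(\zeta)^{-1}f_1,\qquad
e=|\zeta|^{ij_+}|1-\zeta|^{ij_-}.
\]
Here $(\lambda-\lambda^{-1})^2=1/(\zeta(\zeta-1))$. The coefficients are locally
integrable, which proves boundedness and the existence of the limits. The limits are
continuous in the parameters, so we may assume $p\neq0$ and $\nu\notin\mathbb Z$.

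Eliminating $f_2$ gives the hypergeometric equation for $f_1$, with
\[
a=\frac{\nu-ij}2,\qquad b=\frac{-\nu-ij}2,\qquad c=\frac12-ij_+ .
\]
On either side of $0$, the row with initial value $(1,0)$ has
$f_1={}_2F_1(a,b;c;\zeta)$. On $(0,1)$ we have
$\lambda-\lambda^{-1}=-i/\sqrt{\zeta(1-\zeta)}$. Gauss's formulas for $f_1$ and
$f_1'$ at $1$, with $ab=-|p|^2/4$, then give
\[
f_1(1)=\frac{\Gamma(c)\Gamma(c-a-b)}{\Gamma(c-a)\Gamma(c-b)},\qquad
f_2(1)=-\frac{ip}2\,\frac{\Gamma(c)\Gamma(a+b+1-c)}{\Gamma(1+a)\Gamma(1+b)} .
\]
This is the first row of \eqref{Phi}. Conjugation by $\sigma_1$ sends $(j_\pm,p)$ to
$(-j_\pm,\bar p)$ and gives the second row.

On $\zeta<0$ the solution normalized at $0$ is $\Phi_+^{-1}y_+$. Let
$\Pi_\varepsilon=\frac12+\varepsilon\Theta_\infty/\nu$ be the spectral projectors of
$\Theta_\infty$. The coefficient of $|\zeta|^{-\nu/2}$ at infinity is
$\Phi_+^{-1}\Pi_{+1}$. By the expansion of ${}_2F_1$ at infinity, its $(1,1)$ entry
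is $\Gamma(c)\Gamma(-\nu)/(\Gamma(b)\Gamma(c-a))$. The projector $\Pi_{+1}$ has rank
one, and its $(1,1)$ entry is $-b/\nu$. So the first row of $\Phi_+^{-1}\Pi_{+1}$ is
the first row of $\Pi_{+1}$ multiplied by
\[
\frac{\Gamma(c)\Gamma(1-\nu)}{\Gamma(1+b)\Gamma(c-a)} .
\]
Conjugation by $\sigma_1$ and the change $\nu\mapsto-\nu$ now give \eqref{Phipm} for
$\Phi_+$. Outside $[0,1]$, the substitution $\zeta\mapsto1-\zeta$ exchanges $s_+$ and
$s_-$, and gives $\Phi_-$.
\end{proof}

\subsection{Computing the monodromy data at $t=\infty$}

\begin{lemma}\label{lem:avg}
Let $\Psi'=\Psi\cA$ on an interval, with $\cA=\sum_if_ic_i+\mathcal B$ a finite sum.
Assume that the $c_i$ are bounded, periodic and of mean zero, and that the $f_i$ are
scalar. Assume also that $f_i=O(d^{-1/2})$, $f_i'=O(d^{-3/2})$ and
$\mathcal B=O(d^{-1})$ for some function $d\ge1$. With
$Z=\sum_if_i\,\partial^{-1}c_i$, the function $\Psi e^{-Z}$ solves a system with
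coefficient
\[
\mathcal B+\tfrac12\sum_{i,k}f_if_k\,[\partial^{-1}c_i,c_k]+O(d^{-3/2}).
\]
\end{lemma}

\begin{proof}
The new coefficient is
\[
e^Z\cA e^{-Z}-(e^Z)'e^{-Z}=\cA-Z'+[Z,\cA]-\tfrac12[Z,Z']+O(d^{-3/2}),
\]
and $Z'=\sum f_ic_i+O(d^{-3/2})$.
\end{proof}

A second application replaces the periodic commutators by their means, with a further
error $O(d^{-3/2})$. For the equation in \eqref{abel}, with $d=x$, the resulting
coefficient is $s[c]/x+O(x^{-3/2})$. Since $x^{s[c]}\in K$, the limit in \eqref{abel}
exists, and
\begin{equation}\label{abelrate}
f(R)=\big(\mathcal L[c]+O(R^{-1/2})\big)R^{s[c]} .
\end{equation}
For both $L_\pm^{in}$ and $L_\pm^{out}$ in \eqref{Ls} one has $s[c]=-s_\pm$.

\begin{proposition}\label{prop:inf}
For every solution, $U(t,w)\in KU_\infty(w)K$. For a non-resonant solution there is
$N\in G$ such that $\Theta=N\Theta_\infty N^{-1}$ and, for all real $w$,
\[
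(g_+,U,g_-)\sim\big(N\Phi_+(L_+^{out})^{-1},\;U_\infty,\;
N\Phi_-(L_-^{out})^{-1}\big).
\]
\end{proposition}

\begin{proof}
We work in the frame of Proposition \ref{prop:rad}, at fixed real $w$. Let $d$ be the
distance from $\theta$ to the nearer edge. We fix a large $R$, let $t\to\infty$, and
then let $R\to\infty$.

\emph{Away from the edges.} Suppose that $d\ge R$ and that $\zeta$ stays bounded. Then
$d=O(t)$, $\lambda^{\pm1}=O(\sqrt{t/d})$ and
$\partial_\theta\lambda^{\pm1}=O(\sqrt t\,d^{-3/2})$. By \eqref{fields},
\[
\cA=\frac{\lambda\sa_+-\lambda^{-1}\sa_-}{2\sqrt t}
-\frac{[\sfb_+-\sfb_-,\sa_+-\sa_-]}{8t}
+\frac{\lambda-\lambda^{-1}}{2t}\mu+O(d^{-3/2}).
\]
Apply Lemma \ref{lem:avg} to the first term. The mixed commutators that it produces
cancel those of the second term, and we are left with
\[
\frac{\lambda^2-1}{8t}[\sfb_+,\sa_+]+\frac{\lambda^{-2}-1}{8t}[\sfb_-,\sa_-]
+\frac{\lambda-\lambda^{-1}}{2t}\mu+O(d^{-3/2}).
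\]
We have $\lambda^2-1=-1/\zeta$, $\lambda^{-2}-1=1/(\zeta-1)$ and
$\av{[\sfb_\pm,\sa_\pm]}=\pm4s_\pm+O(t^{-1/2})$. A second application of the lemma
therefore gives the coefficient
\begin{equation}\label{averaged}
\frac1{2t}\cM(\zeta)+O(d^{-3/2}).
\end{equation}
The total gauge transformation is $1+O(d^{-1/2})$. Now use the boundedness in Lemma
\ref{lem:hyp} and variation of constants. Along any interval in this region, the
transport equals that of \eqref{model} up to $O(R^{-1/2})$, uniformly in $t$.

\emph{Near the edges.} Consider $d\le R$ on one side of the edge $\theta=w\mp t$. Use
$d$ as the variable and conjugate by $(2t)^{s_\pm}$. The coefficient then converges
in $L^1(0,R)$ to $c(d)/\sqrt{2d}$. Here $c$ is the function defining $L_\pm^{in}$
inside the cone, and the one defining $L_\pm^{out}$ outside. By \eqref{abelrate}, the
transport from the edge to distance $R$ is
\begin{equation}\label{edge}
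(2t)^{-s_\pm}\big(L_\pm^{in/out}+O(R^{-1/2})+o(1)\big)\,(R/2t)^{-s_\pm}.
\end{equation}
By Lemma \ref{lem:hyp}, the transport across the rest of the cone is
\[
(R/2t)^{s_+}\big(\Phi+O(R^{-1/2})+o(1)\big)(R/2t)^{-s_-}.
\]
The powers of $R/2t$ cancel in the product, and we get
\begin{equation}\label{Ulim}
(2t)^{s_+}\,U(t,w)\,(2t)^{-s_-}\longrightarrow U_\infty(w).
\end{equation}
The double coset $KUK$ is compact and independent of $t$. This proves the first
claim.

\emph{Far from the cone.} Assume non-resonance. In the variable
$z=(w-\theta)/2t=\frac12-\zeta$, equation \eqref{shift} has step $h=\pi/t$. Write
$T=1+hW_t(z)$. For large $t$, the function $W_t$ is holomorphic in $|z|>1$, and
$W_t=g^{-1}\Theta g/z+O(z^{-2})$.

The computation leading to \eqref{averaged} also holds for complex $w$ with $|z|=2$,
taking $d=t$. The gauge transformation is then $1+O(t^{-1/2})$. It changes by
$O(t^{-3/2})$ over one period, since only $\lambda$ fails to be periodic. Hence
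\[
W_t(z)=\cM(\tfrac12-z)+O(t^{-1/2})
\]
on $|z|=2$, uniformly in $\theta$. By the maximum principle, the same holds on
$|z|\ge2$.

Let $Y_t$ be the solution of Lemma \ref{lem:diff} for $(h,W_t)$. By the continuity in
that lemma, $Y_t(z)\to y_+(\frac12-z)$ at a fixed large real $z$. By its uniqueness
statement,
\[
\Psi_+=(2t)^{-\Theta}g\,Y_t=N(t)\,e^XY_t,\qquad N(t):=(2t)^{-\Theta}\gamma(t).
\]
We transport this solution to the edge, using \eqref{averaged}, Lemma \ref{lem:hyp}
and \eqref{edge}. The reflected argument applies to $\Psi_-$, with the same $N(t)$.
The result is
\begin{equation}\label{glim}
N(t)^{-1}g_\pm(t,w)\,(2t)^{-s_\pm}\longrightarrow\Phi_\pm L_\pm^{out}(w)^{-1}.
\end{equation}

Since $g_+K$ is conserved, \eqref{glim} shows that $N(t)$ stays in a compact subset
of $G$. Choose $t_n\to\infty$ with $N(t_n)\to N$; this choice does not involve $w$.
From $N(t)^{-1}\Theta N(t)=\gamma^{-1}\Theta\gamma$ we get
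$\Theta=N\Theta_\infty N^{-1}$. The classes of \eqref{equiv} are compact, so
\eqref{Ulim} and \eqref{glim} finish the proof.
\end{proof}

\section{The big bang}\label{sec:bang}

In this section we use the frame \eqref{iwasawa}.

\subsection{Kasner exponents: proof of Theorem \ref{thm:kasner}}

Ringstr\"om proved \cite[Proposition 1.3]{R06} that for every solution and every $w$,
\begin{equation}\label{avel}
\lim_{t\to0}\ \sup_{|\theta-w|\le t}
\Big(\big||tP_t|-v(w)\big|+te^P|Q_t|+t|P_\theta|+te^P|Q_\theta|\Big)=0 .
\end{equation}
By \eqref{AB} and the connectedness of the cone, $tB_t\to\pm\frac12v(w)\sigma_3$
uniformly in the cone, with a fixed sign. Also $tB_\theta\to0$ and $tA_\theta\to0$
there.

Put $\theta=w+t\xi$, $-1<\xi<1$. Then
\[
\cA\,d\theta=\Big(tA_\theta-i\,\frac{tB_t-\xi\,tB_\theta}{\sqrt{1-\xi^2}}\Big)d\xi .
\]
The coefficient converges in $L^1(-1,1)$ to a constant matrix times
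$(1-\xi^2)^{-1/2}$. Therefore
\begin{equation}\label{U0}
U(t,w)\longrightarrow\exp\Big(-i\pi\lim_{t\to0}tB_t(t,w)\Big)
=e^{\mp i\pi v(w)\sigma_3/2}.
\end{equation}
The function $\frac12\tr UU^T$ is constant on double cosets of $K$. It equals
$\cos\pi v(w)$ on the limit \eqref{U0}. By Proposition \ref{prop:inf}, it equals
$\frac12\tr U_\infty U_\infty^T$ for all $t$. This proves \eqref{main}. \qed

\begin{remark}
The right-hand side of \eqref{main} is continuous in $w$, whereas $v$ jumps at true
spikes \cite{R06}. So the ambiguity $v\mapsto2k\pm v$ cannot be removed by any
formula that is continuous in $w$.
\end{remark}

\subsection{The remaining data: proof of Theorem \ref{thm:full}}

Let $u$ be a non-resonant low-velocity solution. We show that
$g_\pm(t,w)\to H_\pm(w)$ as $t\to0$. By reflection it is enough to treat $g_+$.

With matrix units $E_{12},E_{21}$, formula \eqref{AB} gives
\begin{equation}\label{J}
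J=\tfrac12\Ad(n(Q))\big(dP\,\sigma_3+dQ\,(e^{2P}E_{12}+E_{21})\big).
\end{equation}
We decrease $\delta$ whenever necessary. By \eqref{low}, $tJ_t=\cJ+O(t^\delta)$, so
$\av\cJ=\Theta$. Also $t^2J_\theta\to0$, because $v<1$. Hence the coefficient of
\eqref{chi} converges to that of \eqref{chi0}, uniformly for complex $w$ with
$|w-\theta|$ bounded below. Lemma \ref{lem:diff}, with $h=2\pi$, gives
\begin{equation}\label{chiconv}
\Psi_+g^{-1}\longrightarrow\chi^0_+(\theta;w)\qquad\text{for each }\theta<w .
\end{equation}

It remains to reach the edge. Fix $w$, and let $v,V,g_0$ denote the values at $w$.
Since $v<2v<1+v$, we can choose $\delta<1-v$ and $\epsilon_0<1$ such that
\[
v+\delta\le2v(\theta)\le1+v-\delta\qquad\text{for }|\theta-w|\le\epsilon_0 .
\]
For $t\le d:=w-\theta\le\epsilon_0$, put $\varrho=d+\sqrt{d^2-t^2}\in[d,2d]$ and write
$\Psi_+g^{-1}=\Xi\,\varrho^{-V}g_0^{-1}$. Equation \eqref{chi} becomes
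\begin{equation}\label{Xi}
\Xi^{-1}\partial_\theta\Xi=\frac1{\sqrt{d^2-t^2}}\Ad(\varrho^{-V}g_0^{-1})
\Big(tJ_t-\cJ(w)+\frac{t^2}\varrho J_\theta\Big).
\end{equation}
We have $g_0=n(q(w))\,b$ with $b$ upper triangular. So for a traceless matrix $E$,
with $\widetilde E=\Ad(n(-q(w)))E$,
\[
\big|\Ad(\varrho^{-V}g_0^{-1})E\big|\le
C\big(d^{v}|\widetilde E_{12}|+|\widetilde E_{11}|+d^{-v}|\widetilde E_{21}|\big).
\]
Both $\Delta:=Q-q(w)$ and $tQ_t$ are $O(d^{v+\delta})$, and
$e^{2P}=O(t^{-1-v+\delta})$. We estimate the two parts of \eqref{Xi} using \eqref{J}.
\begin{itemize}
\item For $E=tJ_t-\cJ(w)$ we have $\widetilde E=O(d^\delta)$ and
$\widetilde E_{21}=O(|\Delta|+|tQ_t|)$. Its contribution is $O(d^\delta)$.
\item The matrix $\varrho^{-V}n(\Delta)\varrho^{V}$ is bounded, $P_\theta=O(|\log t|)$
and $Q_\theta=O(1)$. So the term with $J_\theta$ contributes at most
\[
C\,\frac{t^2}d\big(|\log t|+d^{v}t^{-1-v+\delta}+d^{-v}\big)=O(t^\delta).
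\]
\end{itemize}

The right-hand side of \eqref{Xi} is thus $O(d^\delta/\sqrt{d^2-t^2})$. For
$\epsilon\le\epsilon_0$, its integral over $t\le d\le\epsilon$ is
$O(\epsilon^\delta)$, uniformly in $t$. Hence
\[
\Xi|_{d=t}=\Xi|_{d=\epsilon}\,\big(1+O(\epsilon^\delta)\big).
\]
By \eqref{chiconv}, $\Xi|_{d=\epsilon}\to\chi^0_+(w-\epsilon;w)\,g_0\,(2\epsilon)^V$
as $t\to0$. It follows that the limit \eqref{H} exists, and that
$\Xi|_{d=t}\to H_+(w)$.

At $d=t$ we have $g_+=\Xi\,t^{-V}g_0^{-1}g$, and
\[
t^{-V}g_0^{-1}g=\big(t^{-V}b^{-1}t^{V}\big)\big(t^{-V}n(\Delta)t^{V}\big)
\big(t^{-V}e^{P\sigma_3/2}\big).
\]
The three factors tend to $e^{-\phi(w)\sigma_3/2}$, $1$ and $e^{\phi(w)\sigma_3/2}$.
So $g_+(t,w)\to H_+(w)$.

By \eqref{U0} and Proposition \ref{prop:cons}, the monodromy data of $u$ are therefore
represented by $(H_+,e^{-i\pi V},H_-)$. Comparison with Proposition \ref{prop:inf}
gives \eqref{full}.

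Conversely, suppose that \eqref{full} holds with the radiation data of $u'$. The first
equation shows that $u$ and $u'$ have the same $\nu^2$, so $u'$ is non-resonant. Let
$N_1$ be the matrix that Proposition \ref{prop:inf} attaches to $u'$. Then $u$ and
$NN_1^{-1}u'$ have the same charge and the same monodromy data. They are equal by
Theorem \ref{thm:rh}. \qed

\section{Outlook and Discussion}

Theorem \ref{thm:kasner} covers all solutions, while Theorem \ref{thm:full} has two
restrictions. The first is non-resonance, which excludes the values
$\nu^2=1,4,9,\dots$ of a single conserved number. At those values logarithms can
enter Lemma \ref{lem:diff}. The second is low velocity. Theorem \ref{thm:rh} and
Proposition \ref{prop:inf} apply to solutions with spikes, but we have not expressed
$g_\pm$ through singularity data in that case.

We have also not described which monodromy data occur. That would require an
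existence theorem for the Riemann--Hilbert problem with freely given data.

Einstein--Maxwell fields and higher-dimensional vacuum gravity lead to the same Lax
pair with other symmetric spaces as target. In the variable $\lambda$, the model
\eqref{model} is a Fuchsian system with poles at $0,\pm1,\infty$. We expect its
connection matrices to replace \eqref{Phi} and \eqref{Phipm} in those theories.

\end{document}
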